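# Invariant Gibbs dynamics for the three-dimensional Hartree NLS with β > 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng, Nahmod and Yue proved almost sure global existence of strong solutions, and invariance of the Gibbs measure, for the Hartree NLS on $\mathbb T^3$ when the potential is smoothing of order $\beta$ sufficiently close to $1$. They predicted the same result for all $\beta>1/2$. We prove this for a class of potentials containing all Bessel potentials of order $\beta>1/2$. For nonnegative potentials with only the Fourier decay $|\hat V(k)|\lesssim\langle k\rangle^{-\beta}$, we reach $\beta>5/8$.

## 1. Introduction

### Setting

The torus $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ carries normalized Lebesgue measure. The letters $J,K,L,M,N,R$ denote dyadic integers. Let $\Pi_N$ be the projection onto $\langle k\rangle\le N$, and put $n_k=\langle k\rangle^{-2}$. Let $V$ be real and even with $\hat V(0)=1$. Set $\sigma_N=\sum_{\langle j\rangle\le N}n_j$, and let $\mathcal C_N$ be the Fourier multiplier $\sum_{\langle j\rangle\le N}\hat V(k-j)n_j$. For $u=\Pi_Nu$ define
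$$\mathcal F_N(u)=\Pi_N[(V*|u|^2)u]-\sigma_Nu-\mathcal C_Nu,$$
$$\mathcal V_N(u)=\tfrac12\int(V*|u|^2)|u|^2-\sigma_N\|u\|_2^2-\langle\mathcal C_Nu,u\rangle+c_N .$$
For general $u$, apply these to $\Pi_Nu$.

Let $\mu$ be the law of $\sum_k\langle k\rangle^{-1}g_ke^{ik\cdot x}$, where the $g_k$ are independent standard complex Gaussians. Choose $c_N$ so that $\mathbb E_\mu\mathcal V_N=0$. Then $\mathcal F_N$ and $\mathcal V_N$ are Wick polynomials. Put $d\nu_N=Z_N^{-1}e^{-\mathcal V_N}d\mu$, and let $\Phi^N_t\phi$ be the solution of
$$(i\partial_t+\Delta)u=\mathcal F_N(u),\qquad u(0)=\Pi_N\phi .\tag{1.1}$$

### Previous results

Suppose $V\ge0$ and $|\hat V(k)|\lesssim\langle k\rangle^{-\beta}$. Bourgain [B] constructed the limiting invariant dynamics for $\beta>2$. Deng, Nahmod and Yue [DNY] did so for $\beta>\beta_0$, where $\beta_0<1$ is an unspecified constant close to $1$. They expected the result to hold for $\beta>1/2$, and left this open.

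To our knowledge [DNY] is still the best result. For example, the recent paper [NZZ] takes its three-dimensional flow from [DNY]. For the wave equation, whose Duhamel operator gains a derivative, the cases $\beta>0$ and $V=\delta$ are known [Br, BDNY].

### New results

Let $P_R$, $R\ge1$, be smooth even Littlewood–Paley multipliers supported in $R/2<|q|<2R$, with sum $1$ on $\mathbb Z^3\setminus\{0\}$. Put $V_R=P_RV$. Our hypotheses are:

- **(H1)** For some $\beta>1/2$, we have $\|V_R*f\|_{L^{5/2}}\le CR^{-\beta}\|f\|_{L^{5/2}}$ for all $R$ and $f$.
- **(H2)** $\sup_N\mathbb E_\mu e^{-2\mathcal V_N}<\infty$.

Hypothesis (H1) implies $|\hat V(k)|\lesssim\langle k\rangle^{-\beta}$. By Lemma 3.1, $\mathcal V_N$ then converges almost surely to a limit $\mathcal V$. Hypothesis (H2) ensures that $\nu_N$ converges in total variation to the Gibbs measure $d\nu=Z^{-1}e^{-\mathcal V}d\mu$.

**Theorem 1.1.** *Assume (H1) and (H2). There are $c>0$ and a Borel set $\Sigma\subset H^{-1/2-}:=\bigcap_{r<-1/2}H^r$, with $\nu(\Sigma)=1$, such that the following hold.*

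1. *For $\phi\in\Sigma$, $T>0$ and $r<-1/2$, the solutions $\Phi_t^N\phi$ converge in $C([-T,T];H^r)$ to a limit $u(t)=\Phi_t\phi$. In $C([-T,T];H^{-1})$ the error is $O_{\phi,T}(N^{-c})$.*
2. *The limit $\mathcal F(u)=\lim_N\mathcal F_N(u)$ exists in $C([-T,T];H^{-1})$, and $(i\partial_t+\Delta)u=\mathcal F(u)$.*
3. *For all real $t,t'$, we have $\Phi_t\Sigma=\Sigma$ and $\Phi_{t+t'}=\Phi_t\Phi_{t'}$, and $\Phi_t$ preserves $\nu$.*

In [DNY, Proposition 1.2], (H2) is taken from [Br, OOT], which treat real fields and particular potentials. We include a proof for complex fields.

**Proposition 1.2.** *Suppose $V\ge0$ and $|\hat V(k)|\lesssim\langle k\rangle^{-\beta}$ with $\beta>1/2$. Suppose also that either $\hat V\ge0$, or $V$ is bounded below by a positive constant near the origin. Then (H2) holds.*

**Corollary 1.3.** *The conclusions of Theorem 1.1 hold:*

- *(i) for the Bessel potential $\hat V(k)=\langle k\rangle^{-\beta}$, for every $\beta>1/2$;*
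- *(ii) for every $V\ge0$ satisfying (H2) and $|\hat V(k)|\lesssim\langle k\rangle^{-\beta}$ with $\beta>5/8$.*

*Proof.* Any potential with $\|V_R\|_{L^1}\lesssim R^{-\beta}$, $\beta>1/2$, satisfies (H1). The Bessel potential has this property and satisfies Proposition 1.2. In (ii), convolution with $V_R$ has norm $O(R^{-\beta})$ on $L^2$ and $O(1)$ on $L^\infty$. Its norm on $L^{5/2}$ is therefore $O(R^{-4\beta/5})$. ∎

The value $1/2$ is the threshold at which the Gibbs measure becomes singular with respect to $\mu$; see [Br, OOT] for real fields. We do not treat $\beta\le1/2$.

### Method

Following Bourgain and Bulut [BB], we use the invariance of $\nu_N$ already in the local theory. It shows that the nonlinear solution $u$ obeys Gaussian bounds at every time. Hence $u-e^{it\Delta}u(0)$ obeys Gaussian $L^\infty$ bounds on every frequency cube. Combining these bounds with decoupling reduces the loss in the bilinear Strichartz estimate from $R^{1/2}$ to $R^{1/4}$ (Lemma 4.1). This removes the need for higher-order expansions.

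Two interactions need separate treatment.

- The resonant exchange term mainly rotates Fourier coefficients, as observed in [DNY, §6.5]. We remove it by a gauge transformation.
- High frequencies feed back into low frequencies of $|u|^2$ with no decay. Here we use the unitarity cancellation of [B, DNY] in commutator form. A related commutator argument for regular potentials appears in [NZZ]. Where [DNY] uses independence, we take a union bound over a net of potentials.

## 2. Preliminaries

We may assume $1/2<\beta<1$. Fix
$$\eta=\beta-\tfrac12,\qquad c_1=\frac{\eta}{20},\qquad\delta=10^{-4},\qquad c_2=\frac{\delta c_1^2}{120},\qquad0<\epsilon\ll s\ll\eta c_2 .$$
Constants $C$ in exponents are absolute. Let $\Lambda_K=\{K/2<\langle k\rangle\le K\}$. Write $f_K=\Delta_Kf$ for the projection of $f$ onto $\Lambda_K$, and $f_Q$ for its projection onto a cube $Q\subset\mathbb Z^3$. Let $S_R=\sum_{R'\le2R}P_{R'}$. Its symbol equals $1$ for $0<|q|\le2R$, and its kernel is bounded in $L^1$.

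### The gauged equation

The quantity $\lambda_N(\phi)=\|\Pi_N\phi\|_2^2-\sigma_N$ is conserved. The function $u=\Psi^N_t\phi:=e^{it\lambda_N(\phi)}\Phi^N_t\phi$ solves
$$(i\partial_t+\Delta)u=\Pi_N\sum_{R\le4N}\mathcal N_R(u,u,u)+\omega^N(u)u .\tag{2.1}$$
Here $\omega^N(u)$ is the real multiplier
$$\omega_k^N=\sum_{j\ne k,\ \langle j\rangle\le N}\hat V(k-j)(|\hat u_j|^2-n_j)-n_k,$$
and
$$\mathcal N_R(f_1,f_2,f_3)=(V_R*(f_1\bar f_2))f_3-\mathcal D_R(f_1,f_2,f_3),$$
$$\widehat{\mathcal D_R}(k)=\hat f_1(k)\sum_j\hat V_R(k-j)\overline{\hat f_2(j)}\hat f_3(j).$$
Thus $\mathcal N_R$ is a sum over $k_1-k_2+k_3=k_4$ with $k_2\notin\{k_1,k_3\}$. Let $\mathcal N_{R,\Omega}$ be the part where $|k_1|^2-|k_2|^2+|k_3|^2-|k_4|^2=\Omega$.

All frequencies in $\mathcal D_R$ lie within $2R$ of each other. If two inputs have Fourier coefficients bounded by $a$ there, and the remaining input is $f$, then
$$\|\mathcal D_R\|_{L^2_x}\lesssim R^3a^2\|f\|_{L^2_x}.\tag{2.2}$$

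Both (1.1) and (2.1) are Hamiltonian and conserve the mass and the energy. Hence, under $\nu_N$, both $\Phi_t^N\phi$ and $\Psi_t^N\phi$ have the law of $\Pi_N\phi$.

### Function spaces

Let $X^{0,b}$ be the usual Bourgain space, with $b=\frac12+\epsilon$. For $I=[0,t]\subset[0,T]$ put
$$X=X^{0,b}(I),\qquad\|F\|_{\mathcal Y}=\|1_IF\|_{X^{0,-1/2+2\epsilon}},$$
$$\|f\|_{X_a}=\sup_KK^{-a}\|f_K\|_X,\qquad\|F\|_{\mathcal Y_a}=\sup_KK^{-a}\|F_K\|_{\mathcal Y}.$$
For space-time functions, $\|\cdot\|_p$ is the norm of $L^p(I\times\mathbb T^3)$.

We use the following standard facts [T, §2.6]. The space $X$ embeds in $C_tL^2_x$, and estimates for free solutions transfer to $X$. Indicators of time intervals act boundedly on $\mathcal Y$. If $(i\partial_t+\Delta)f=F$ and $F$ is supported in an interval $I'\subset I$, then
$$\|f\|_X\lesssim_T\|f(0)\|_2+|I'|^{\epsilon/2}\|F\|_{\mathcal Y}.\tag{2.3}$$
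We record two further principles.

**Interpolation.** If $\|F\|_{X^{0,-b}}\le a$ and $\|F\|_{L^2}\le aK^C$, then $\|F\|_{\mathcal Y}\lesssim aK^{C'\epsilon}$. This is Hölder's inequality.

**Gronwall principle.** Suppose $(i\partial_t+\Delta)f=F$, and $\|F\|_{\mathcal Y}\le C_1\|f\|_X+a$ on every $[0,t']\subset I$. Then $\|f\|_X\lesssim_{C_1,T}\|f(0)\|_2+a$.

Indeed, split $F$ at time $t'$ and apply (2.3) on $[0,t'+\tau]$. For small $\tau=\tau(C_1,T)$, the contribution of $[t',t'+\tau]$ can be absorbed, and we iterate. The same argument applies to the weighted spaces.

### Cited estimates

**(T1)** [BD, Theorem 2.4, with Galilean invariance.] If $\hat f$ is supported in a cube of side $a\ge1$, then on bounded time intervals, for every $\epsilon'>0$,
$$\|e^{it\Delta}f\|_{10/3}\lesssim a^{\epsilon'}\|f\|_2,\qquad\|e^{it\Delta}f\|_4\lesssim a^{1/4+\epsilon'}\|f\|_2 .$$

**(T2)** [BD, Theorem 2.2, rescaled.] Let $\xi$ range over a $1$-separated subset of $\{|\xi|\lesssim R\}\subset\mathbb R^2$. The average of $|\sum a_\xi e^{i(\xi\cdot x-t|\xi|^2)}|^4$ over $t\in[0,2\pi]$ and $x$ in any square of side at least $R$ is $\lesssim R^{\epsilon'}\|a\|_{\ell^2}^4$.

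**(T3)** [DNY2, Proposition 4.14; K, Theorem 1.3.] Let $h$ be a deterministic tensor whose indices take at most $K^C$ values. Let
$$H_{xy}=\sum h_{xyk_1\dots k_d}\,g^\pm_{k_1}\cdots g^\pm_{k_d},\qquad g^+=g,\quad g^-=\bar g,$$
and suppose no term contains both $g_k$ and $\bar g_k$. Then, for $p<\infty$,
$$\big\|\,\|H\|_{\rm op}\big\|_{L^p}\lesssim_{p,\epsilon',d}K^{\epsilon'}\max_{E\subset\{1,\dots,d\}}\|h\|_{(x,k_E)\to(y,k_{E^c})}.$$
The norms on the right are $\ell^2\to\ell^2$ operator norms.

We also use hypercontractivity: a Hilbert-space-valued Gaussian polynomial $F$ of degree $d$ satisfies $\|F\|_{L^p}\le p^{d/2}\|F\|_{L^2}$ for $p\ge2$.

## 3. Gaussian bounds

Let $\mathcal M_K$ consist of the multipliers
$$e^{ik\cdot x_0}\quad(x_0\in\mathbb T^3),\qquad K^\beta\hat V(k-j)\quad(\langle j\rangle\le K/8).$$
They are uniformly bounded on $\Lambda_K$. Given $\phi$, a *G-function of frequency $K$* is a function $e^{it\Delta}m\phi_K$ with $m\in\mathcal M_K$.

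We now list seven families of inequalities at scale $K$. In them, $K_i\le K$, $R\le4K$, $\phi^i=m_i\phi_{K_i}$ with $m_i\in\mathcal M_{K_i}$, and $\ell^i=e^{it\Delta}\phi^i$ for $t\in\mathbb R/2\pi\mathbb Z$.

**(A1)** For every cube $Q$ of side $a\ge1$: $\ \|\ell^1_Q\|_\infty\le\min(a,K_1)^{3/2}/K_1$.

**(A2)** Every Fourier coefficient of $\phi_{K_1}\bar\phi_{K_2}$ differs from its $\mu$-mean by at most $\max(K_1,K_2)^{-1/2}$. Also,
$$\|S_R(\ell^1\overline{\ell^2})\|_\infty\le R^{3/2}\max(R,K_1,K_2)^{-1/2}.$$

**(A3)** For $\langle k\rangle\le K$:
$$\Big|\sum_{j\in\Lambda_{K_1}\setminus\{k\}}\hat V(k-j)(|\hat\phi_j|^2-n_j)\Big|\le(K_1+|k|)^{-\beta}.$$

**(A4)** $\|\mathcal F_K(\phi)-\mathcal F_{K/2}(\phi)\|_{H^{-1}}\le K^{-\eta}$, where $\mathcal F_{1/2}=0$.

**(A5)** For $\|f\|_2=1$: $\ \|S_R(\overline{\ell^1}e^{it\Delta}f)\|_2\le1+\min(R,K_1)^{3/2}/K_1$.

**(A6)** For all $\Omega\in\mathbb Z$: $\ \|\mathcal N_{R,\Omega}(\phi^1,\phi^2,\phi^3)\|_2\le R^{-\eta}$. The same holds with any one $\phi^i$ replaced by an arbitrary unit vector of $L^2$.

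The last family needs more notation. Let $J\in\{K/2,K\}$ with $J\ge8$, and let $L$ be the largest dyadic integer with $L\le J^\delta$. Put $\Pi=\Pi_K-\Pi_{J/8}$. Let $\chi$ be the multiplier $\chi_0(\langle k\rangle/J)$, where $\chi_0$ is a fixed real smooth function, equal to $1$ on $[1/4,1]$ and supported in $[1/6,3/2]$.

Let $\mathcal P_L$ be the set of real potentials $\widetilde W(t,x)$, $|t|\le L$, with frequencies in $0<|q|\le2L$, whose Fourier coefficients

- lie in $L^{-10}\mathbb Z[i]$ and have modulus at most $L$, and
- are constant on each time interval $[jL^{-200},(j+1)L^{-200})$.

Then $\log|\mathcal P_L|\lesssim L^{205}$. For $\widetilde W\in\mathcal P_L$, define the unitary operator $U(t)$ on $\operatorname{Ran}\Pi$ by
$$i\partial_tU=(-\Delta+\Pi\widetilde W\Pi)U,\qquad U(0)=1.$$
For $K_1,K_2\in\{J/2,J\}$ and $0<|q|,|q'|\le2L$, put
$$O=\Delta_{K_2}e^{-iq\cdot x}\Delta_{K_1},\qquad O(t)=U(t)^*OU(t),\qquad E_{q'}(t)=U(t)^*\Pi e^{iq'\cdot x}\Pi U(t).$$

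**(A7)** $\big\|\langle[O(t),E_{q'}(t')]\Pi\chi\phi,\Pi\chi\phi\rangle\big\|_{L^2_{t,t'}([-L,L]^2)}\le J^{-1/3}$.

Define $\mathsf A_K(\phi)$ to be $K^{-\epsilon}$ times the supremum of (left side)/(right side) over all these inequalities. It depends only on $\Pi_K\phi$, and is unchanged when $\phi$ is multiplied by a constant phase. Each ratio is the norm of a polynomial of degree at most three with coefficients $O(K^C)$. So, for an absolute constant $C_0$,
$$|\mathsf A_K(\phi)-\mathsf A_K(\phi')|\lesssim K^{C_0}(1+\|\phi\|_{H^{-3}}+\|\phi'\|_{H^{-3}})^2\|\phi-\phi'\|_{H^{-3}}.\tag{3.1}$$

**Lemma 3.1.** *For every $p<\infty$,*
$$\|\mathsf A_K\|_{L^p(\mu)}\lesssim_pK^{-\epsilon/2},\qquad\|\mathcal V_K-\mathcal V_{K/2}\|_{L^p(\mu)}\lesssim_pK^{-\eta}.$$

*Proof.* The polynomials in (A1)–(A6) are Lipschitz in $t$, $x$ and the translation parameters, with constant $CK^C(1+\|\Pi_K\phi\|_2)^3$. We may therefore restrict these parameters to a grid of $K^C$ points. A maximum of $K^C$ random variables costs a factor $K^{C/p}$ in $L^p$, and we may take $p$ large. So it suffices to treat fixed parameters, apart from two larger families addressed below.

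We use repeatedly that
$$\sum_{k\in\text{ball of radius }R}n_k\lesssim R,\qquad\sum_{k\in\Lambda_K\cap S}n_k\lesssim1\quad\text{for any plane or sphere }S.\tag{3.2}$$

*(A1)–(A4).* For (A1)–(A3), direct summation shows that the standard deviation is at most a constant times the right side. The second moments of $\mathcal V_K-\mathcal V_{K/2}$ and of the left side of (A4) are bounded by a constant times
$$\sum_{\substack{k_1-k_2=k_4-k_3\\ \max\langle k_i\rangle>K/2}}|\hat V(k_1-k_2)|^2\prod_{i=1}^4n_{k_i}\lesssim\sum_q\frac{\langle q\rangle^{-2\beta-1}}{K+|q|}\lesssim K^{-2\eta}.$$
Hypercontractivity gives the higher moments.

*(A5).* By Plancherel's theorem, we apply (T3) to a tensor bounded by $Cn_j^{1/2}$ and supported on
$$j\in\Lambda_{K_1},\qquad k=j+q,\qquad\tau=|k|^2-|j|^2,\qquad0<|q|\le4R.$$
Its squared norm $k\to(q,\tau,j)$ is $\lesssim\sup_k\sum_{|j-k|\le4R}n_j\lesssim\min(R,K_1)^3/K_1^2$. Its squared norm $(k,j)\to(q,\tau)$ is $O(1)$ by (3.2), because $(q,\tau)$ confines $j$ to a plane.

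*(A6), three Gaussian inputs.* Fix $k_2$. The nonzero vectors $q=k_1-k_2$ and $r=k_3-k_2$ lie in cubes of sides $O(\min(R,K_1))$ and $O(K_3)$, and $2q\cdot r=-\Omega$. There are $O(K^{\epsilon'}\min(R,K_1)^2K_3^2)$ such pairs. Indeed, if some $q_ir_i\ne0$, fix the other coordinates and use the divisor bound. Otherwise both $q$ and $r$ have a zero coordinate.

Since $K_2\lesssim\max(R,K_1)$, the second moment is
$$\lesssim K^{\epsilon'}R^{-2\beta}K_2\min(R,K_1)^2K_1^{-2}\lesssim K^{\epsilon'}R^{1-2\beta}.$$

*(A6), two Gaussian inputs.* The tensor is bounded by $CR^{-\beta}$ times a factor $n^{1/2}$ for each Gaussian index. There are two kinds of norm in (T3).

First suppose one Gaussian index lies on each side. The matrix is block diagonal, with blocks indexed by the signed sum of the two frequencies on one side and the signed sum of their squares. Within a block, each row and each column is determined by its Gaussian index. This index lies on a fixed sphere or plane, because $k_2\notin\{k_1,k_3\}$. By (3.2), each block has Hilbert–Schmidt norm $O(R^{-\beta})$.

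Next suppose a non-Gaussian index stands alone on one side. The squared norm is then the supremum, over that index, of the sum of the squared entries. Group the indices into the pairs $\{k_1,k_2\}$ and $\{k_3,k_4\}$.

- If each pair contains a Gaussian index, summing over the partner of the fixed index costs $O(R)$. The other Gaussian index then lies on a plane and costs $O(1)$.
- If the Gaussian indices are $k_1,k_2$, there are $O(R^3)$ values of $k_1-k_2$. For each value, $k_1$ and $k_2$ lie on planes and one of them has size $\gtrsim R$. The remaining sum is $O(R^{-2})$.

All norms are therefore $O(R^{1/2-\beta})=O(R^{-\eta})$.

When $k_1,k_2$ are Gaussian, $k_3$ and $\Omega$ are unbounded. We reduce to $K^C$ finite matrices, as in [DNY2, Proposition 4.15]. By almost orthogonality, restrict $k_3$ to a cube $k^0+[0,R)^3$. The cubes with $|k^0|\lesssim K$ give $K^C$ nonzero matrices.

For the other cubes, $k_3\ne k_2$ holds automatically. After translating indices, the matrix depends only on the restriction of the affine function $a(q)=\Omega+2q\cdot k^0$ to
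$$\{q\in\mathbb Z^3:|q|\le2R,\ |a(q)|\le CK^2\}.$$
An affine basis of this set, together with the values of $a$ on the basis, determines both the set and the restriction. Such a basis has at most four points, so there are $K^C$ possibilities.

*(A7).* The commutator has operator norm at most $2$ and rank $O(J^3)$. The covariance $\Gamma=\Pi\chi^2n$ has norm $O(J^{-2})$. So the centered quadratic form has $L^2(\mu;L^2_{t,t'})$ norm $O(LJ^{-1/2})$. By hypercontractivity with exponent comparable to $p+L^{205}$, the maximum over $\mathcal P_L$ costs a factor $O_p(L^{205})$.

The mean is $\operatorname{tr}(O(t)[E_{q'}(t'),\Gamma])$. The symbol $\chi^2n$ has Lipschitz constant $O(J^{-3})$, so
$$\|[\Pi e^{iq'\cdot x}\Pi,\Gamma]\|_{HS}\lesssim LJ^{-3/2}.$$
The Fourier coefficients of $\widetilde W$ have $\ell^1$ norm $O(L^4)$. Duhamel's formula gives $\|[U,\Gamma]\|_{HS}\lesssim L^6J^{-3/2}$, and hence the same bound for $[E_{q'}(t'),\Gamma]$.

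For any matrix $\gamma$ on $\operatorname{Ran}\Pi$, Plancherel's theorem in $t$ and Cauchy–Schwarz on the planes $q\cdot k=\text{const}$ give
$$\|\operatorname{tr}(Oe^{it\Delta}\gamma e^{-it\Delta})\|_{L^2[-L,L]}\lesssim L^{1/2}J\|\gamma\|_{HS}.$$
Apply Duhamel's formula to $U\gamma U^*$, whose Hilbert–Schmidt norm is constant. The same bound follows for $\operatorname{tr}(O(t)\gamma)$, with an extra factor $L^5$. Thus the mean has $L^2_{t,t'}$ norm $O(L^{12}J^{-1/2})$. Finally, $L^{206}J^{-1/2}\le J^{-1/3}$. ∎

Call a $C^1$ path $u$ in $\operatorname{Ran}\Pi_N$ *$A$-controlled* if $\mathsf A_K(u(t))\le A$ for all $K\le N$ and all $t$ in its domain. For such a path and $M\le N$, (A1)–(A3) give, with constants depending on $A$,
$$\begin{gathered}|\hat u_k|\lesssim\langle k\rangle^{-1+\epsilon},\qquad\|u-\Pi_Mu\|_{H^{-1}}+|\lambda_N(u)-\lambda_M(u)|\lesssim M^{-1/3},\\
|\omega_k^N|\lesssim\langle k\rangle^{-\beta+2\epsilon}\ \ (\langle k\rangle\le N),\qquad|\omega^N_k-\omega^M_k|\lesssim M^{-\beta+\epsilon}\ \ (\langle k\rangle\le M).\end{gathered}\tag{3.3}$$
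If $u$ also solves (2.1), then (A4) gives $\|\partial_tu\|_{H^{-3}}\lesssim1$.

Sections 4–6 are deterministic. Their constants depend on $A$ and $T$, but not on the cutoffs or on $I\subset[0,T]$. Negative times are treated identically.

## 4. Multilinear estimates

Let $u,v$ be $A$-controlled paths in $\operatorname{Ran}\Pi_N$. Put $\phi=u(0)$, $\ell=e^{it\Delta}\phi$ and
$$B=1+\|u-\ell\|_{X_s}+\|v-\ell\|_{X_s}.$$
All G-functions are built from $\phi$, and $R\le4N$. Define
$$\|F\|_{\mathcal Z}=\inf\{R^{1/2}\|F_1\|_2+\|F_2\|_{5/2}:F=F_1+F_2\}.$$
This norm is monotone in $|F|$.

**Lemma 4.1.** *Let $f,g\in X$, let $\ell^1$ be a G-function of frequency $K$, and let $w$ be $(u-\ell)_K$ or $(v-\ell)_K$. Then*
$$\|S_R(f\bar g)\|_{5/3}+R^{-1/2}\|S_R(f\bar g)\|_2\lesssim R^\epsilon\|f\|_X\|g\|_X,\tag{4.1}$$
$$\|S_R(f\overline{\ell^1})\|_2+\|S_R(f\overline{\ell^1})\|_{\mathcal Z}\lesssim(RK)^{C\epsilon}R^{1/2}\|f\|_X,\tag{4.2}$$
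$$\|S_R(f\bar w)\|_2\lesssim(RK)^{C\epsilon}R^{1/4}BK^s\|f\|_X.\tag{4.3}$$

*Proof.* For a cube $c$, let $c^*$ be its concentric enlargement by a factor of $10$. Partition $\mathbb Z^3$ into cubes $c$ of side $R$. Then $S_R(f\bar g)=\sum_cS_R(f_{c^*}\bar g_c)$. Estimate (4.1) follows from Hölder's inequality, (T1) and Cauchy–Schwarz in $c$.

*Proof of (4.2).* The $L^2$ bound follows from (A5). So does the $\mathcal Z$ bound if $K\ge R^{3/2}$. Suppose $K<R^{3/2}$, and omit factors $R^{C\epsilon}\|f\|_X$. The $L^2$ norm is $\lesssim\min(R,K)^{3/2}/K$. By (A1) and (T1), the $L^{10/3}$ norm is $\lesssim K^{1/2}$. The $L^{5/2}$ norm is bounded by their geometric mean,
$$\min(R,K)^{3/4}K^{-1/4}\le R^{1/2}.$$

*Proof of (4.3).* We first claim that
$$\|fg\|_2\lesssim R^{1/4+\epsilon}\|f\|_X\|g\|_X\tag{4.4}$$
if $f,g$ have frequencies in balls of radius $O(R)$ whose centres are at distance at least $R^{3/2}$.

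It suffices to treat free solutions on $[0,2\pi]$. We use slab orthogonality, as in [HTT]. Let $e$ be the unit vector along the line joining the centres. Let $f^j,g^j$ be the parts of $f,g$ with $j\le e\cdot k<j+1$.

The space-time frequency $(k+k',|k|^2+|k'|^2)$ determines $|k-k'|^2$. It therefore determines $e\cdot(k-k')$ up to $O(R^2/R^{3/2})$. So each space-time frequency occurs in only $O(R^{1/2})$ of the products $f^jg^{j'}$, and
$$\|fg\|_2^2\lesssim R^{1/2}\sum_{j,j'}\|f^j\|_4^2\|g^{j'}\|_4^2.$$

It remains to show $\|f^j\|_4\lesssim R^{\epsilon'}\|f^j(0)\|_2$. By Galilean invariance, assume the frequencies satisfy $|k|\lesssim R$ and $|e\cdot k|\le1$. Split them into residue classes modulo $3$. Within a class, their projections onto $e^\perp$ are $1$-separated. Expand $e^{-it(e\cdot k)^2}$ in its Taylor series, and apply (T2) to each term on each plane $e\cdot x=\text{const}$. Averaging over large rotated cubes in $\mathbb R^3$ recovers the average over the torus. This proves (4.4).

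Now group the cubes $c$ into cubes $Q$ of side $R\lceil R^{1/2}\rceil$. Put $F_c=S_R(f_{c^*}\bar w_c)$ and $F_Q=\sum_{c\subset Q}F_c=S_R(f_{Q^*}\bar w_Q)$. Then
$$\|S_R(f\bar w)\|_2^2\lesssim\sum_Q\|F_Q\|_2^2+\sum_{\operatorname{dist}(c,c')\ge R^{3/2}}|\langle F_c,F_{c'}\rangle_{L^2_{t,x}}|.$$

Apply (A1) to $\phi$, and also to $u(t)$ or $v(t)$ at each time. This gives $\|w_Q\|_\infty\lesssim K^\epsilon R^{3/4}$. Hence
$$\|F_Q\|_2\lesssim\|f_{Q^*}\|_{10/3}\|w_Q\|_{10/3}^{2/3}\|w_Q\|_\infty^{1/3}\lesssim(RK)^{C\epsilon}R^{1/4}BK^s\|f_{Q^*}\|_X,$$
which handles the first sum.

For the second sum, $S_R^2$ is an integrable superposition of spatial translations $\tau_y$. Therefore
$$|\langle F_c,F_{c'}\rangle|\lesssim\sup_y\|(\tau_yf_{c^*})f_{(c')^*}\|_2\,\|(\tau_yw_c)w_{c'}\|_2 .$$
By (4.4), the second sum is
$$\lesssim R^{1/2+2\epsilon}\Big(\sum_c\|f_{c^*}\|_X\|w_c\|_X\Big)^2\lesssim R^{1/2+2\epsilon}\|f\|_X^2\|w\|_X^2.\qquad∎$$

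For $f=f_K$, let $[f]$ be the infimum of $\|f'\|_X+K^s\|\pi\|$ over all decompositions
$$f=f'+\int1_{t\ge t'}\,e^{it\Delta}m\phi_K\,d\pi(t',m).$$
Here $\pi$ is a complex measure on $I\times\mathcal M_K$ with total variation $\|\pi\|$. Then
$$[u_K]+[v_K]\lesssim BK^s,\qquad\|f\|_{L^\infty_tL^2_x}\lesssim K^{1/2}[f].$$
The time indicators factor out of all our multilinear expressions. So an estimate in terms of $[f]$ needs to be checked only for $f\in X$ and for G-functions, and in the latter case we may lose $K^s$.

**Lemma 4.2.** *Put $J=\max(R,K_1,K_2)$. Let $f$ and $g$ each be supported in one dyadic shell.*

*(a) We have $\|S_R(f\bar g)\|_2\lesssim R^2[f][g]$. If $F$ has frequencies in $0<|q|\le2R$, then $\|Ff\|_{\mathcal Y}\lesssim R\|F\|_2[f]$.*

*(b) $\|\mathcal N_R(u_{K_1},u_{K_2},f)\|_{\mathcal Y}\lesssim B^2J^{-c_1}[f]$.*

*(c) If $f=f_{K_1}$, then*
$$\|\mathcal N_R(f,u_{K_2},v_{K_3})\|_{\mathcal Y}\lesssim B^2R^{-\eta}(JK_3)^{2s}[f].$$
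*If $f=f_{K_2}$, the same bound holds for $\mathcal N_R(v_{K_1},f,v_{K_3})$.*

*Proof.* We estimate $X^{0,-b}$ norms by testing against functions in $X^{0,b}$. We then pass to $\mathcal Y$ by interpolation with the crude bounds
$$\|\mathcal N_R(f_1,f_2,f_3)\|_{L^2_x}\lesssim R^3\prod\|f_i\|_{L^2_x},\qquad\|Ff\|_2\lesssim R^{3/2}\|F\|_2\|f\|_{L^\infty_tL^2_x}.$$
This costs a power $C\epsilon$ of $R$ and of the frequencies of the G-inputs. It costs nothing in the frequency of an input measured in $X$.

Part (a) now follows from (4.1), (4.2) and (A2).

For the other parts, (H1) and (4.1) give
$$\Big|\iint(V_R*F)f\bar g\Big|\lesssim R^{-\beta+\epsilon}\|F\|_{\mathcal Z}\|f\|_X\|g\|_X.\tag{4.5}$$
Suppose each input $f_i$ is either a G-function or an element of $X$, and at least one is a G-function. Let $K_*$ be the maximum of $R$ and the frequencies of the G-inputs. We claim that
$$\|\mathcal N_R(f_1,f_2,f_3)\|_{\mathcal Y}\lesssim R^{-\eta}K_*^{C\epsilon}\prod_{\text{non-G inputs}}\|f_i\|_X.\tag{4.6}$$

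With two or three G-inputs, insert a smooth time cutoff $\vartheta$ equal to $1$ on $[0,T]$. Write the test function and any remaining input as superpositions of modulated free solutions. Then (4.6) follows from (A6), since $\sup_\tau\sum_\Omega|\hat\vartheta(\tau+\Omega)|\lesssim1$.

With one G-input, (4.2) and (4.5) bound $(V_R*(f_1\bar f_2))f_3$. If the G-input is $f_3$, first move the convolution onto the pair formed by $f_3$ and the test function. For $\mathcal D_R$, use Cauchy–Schwarz or Minkowski's inequality: the Fourier coefficients of a G-function have $\ell^2$ norm $\lesssim K_*^\epsilon R^{1/2}$ on any ball of radius $2R$. This proves (4.6).

With no G-input, we have simply $\|\mathcal D_R\|_{L^2_x}\lesssim R^{-\beta}\prod\|f_i\|_{L^2_x}$.

*(c)* Write $u=\ell+(u-\ell)$ and $v=\ell+(v-\ell)$. Terms with a G-input obey (4.6). For the remaining term, use the $L^2$ bound $R^{-\beta}$ for the convolution and apply (4.3) to both pairs. This gives the factor $R^{-\beta}R^{1/4}R^{1/4}=R^{-\eta}$.

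*(b)* Suppose $J>R^{10}$. Then the term vanishes unless $K_1\sim K_2\sim J$. By (a), (A2) and (2.2), its norm is
$$\lesssim(R^{5/2}J^{-1/2+\epsilon}+R^3J^{-3/2+2\epsilon})[f]\lesssim J^{-1/5}[f].$$

Suppose $J\le R^{10}$. It suffices to prove the bound $B^2R^{-\eta}J^{3s}[f]$. Put $w=u-\ell$. By (4.6), only $(V_R*F)f$ remains, with $f\in X$ and $F=S_R(w_{K_1}\bar w_{K_2})$. Apply (A2) to $u(t)$ and to $\phi$. This gives the pointwise bound
$$|F|\le CJ^\epsilon R+|S_R(w_{K_1}\bar\ell_{K_2})|+|S_R(\ell_{K_1}\bar w_{K_2})|.$$
On the set where $|F|>2CJ^\epsilon R$, we use (4.2). On its complement, the $L^{5/2}$ norm of $F$ is $\lesssim(J^\epsilon R)^{1/3}\|F\|_{5/3}^{2/3}$, and we use (4.1). Thus $\|F\|_{\mathcal Z}\lesssim B^2J^{2s+C\epsilon}R^{1/2}$, and (4.5) finishes the proof. ∎

## 5. A priori bounds

**Proposition 5.1.** *Let $u$ be an $A$-controlled solution of (2.1) on $I$. Then*
$$\|u-e^{it\Delta}u(0)\|_{X_s}\lesssim1.$$
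*For $M\le N$, the projection $\Pi_Mu$ solves (2.1) with cutoff $M$, up to an error $e$ with $\|e\|_{\mathcal Y_{2s}}\lesssim M^{-s}$.*

*Proof.* An output of frequency $K$ involves only third inputs of frequency $K_3\lesssim KR$. So Lemma 4.2(b), with $v=u$, gives
$$\|\Delta_K\mathcal N_R(u_{K_1},u_{K_2},u)\|_{\mathcal Y}\lesssim B^3J^{-c_1}(KR)^s,\qquad J=\max(R,K_1,K_2).\tag{5.1}$$
This is summable in $R,K_1,K_2$. Also $\|\omega^N(u)u_K\|_2\lesssim K^{-\eta/2}$ by (3.3).

Let $g(t)$ be the $\mathcal Y_s$ norm on $[0,t]$ of the right side of (2.1). It is continuous, $g(0)=0$, and by (2.3),
$$g(t)\le C(1+t^{\epsilon/2}g(t))^3.$$
Hence $g\lesssim1$ up to a time $\tau(A,T)>0$. Since $u$ is controlled at every time, the argument applies on every interval of length $\tau$. Summing over these intervals bounds the right side of (2.1) on all of $I$. The first claim now follows from (2.3).

For the second claim, (5.1) holds with $B\lesssim1$ for both $u$ and $\Pi_Mu$. Their terms coincide when $J\le M/16$ and $K\le M/4$. The terms with $J>M/16$ sum to $O(M^{-c_1/2}K^s)$. If $K>M/4$, the whole sum is $O(K^s)=O(M^{-s}K^{2s})$. The multiplier terms differ by $O(M^{-\eta/2})$ in $L^2$, by (3.3). ∎

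## 6. Stability

**Theorem 6.1.** *Put $\alpha=s/16$. If $u,v$ are $A$-controlled solutions of (2.1) on $I$, with cutoffs $N\le N'$, then*
$$\sup_{t\in I}\|u(t)-v(t)\|_{H^{-1}}\lesssim\kappa^\alpha,\qquad\kappa:=\|u(0)-v(0)\|_{H^{-1}}+\frac1N-\frac1{N'}.$$

*Proof.* **Step 1: a common cutoff.** We may assume $0<\kappa\le1$. Let $M$ be the largest dyadic integer with $M\le\min(N,\kappa^{-1/2})$, and put $\xi=\kappa^{s/2}$. Either $M=N=N'$, or $M\gtrsim\kappa^{-1/2}$. By (3.3), the frequencies above $M$ contribute $O(\kappa^{1/6})$ to the difference.

Replace $u,v$ by $\Pi_Mu,\Pi_Mv$, and use the notation of Section 4 with cutoff $M$. Write $\omega=\omega^M$ and $z=u-v$. By Proposition 5.1, $B\lesssim1$. Moreover, $u$ and $v$ solve (2.1) with errors $e_u,e_v$ such that
$$\|z(0)\|_2+\|e_u\|_{\mathcal Y_{2s}}+\|e_v\|_{\mathcal Y_{2s}}\lesssim\xi.$$
All estimates below hold uniformly on initial subintervals of $I$.

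**Step 2: the resonant term.** Define the real multiplier $\theta(t)=\int_0^t(\omega(u)-\omega(v))\,dt'$, and put
$$y=z+i\theta\ell,\qquad Y=\|y\|_{X_{2s}},\qquad\mathcal G_R=\mathcal N_R(u,u,u)-\mathcal N_R(v,v,v).$$
Then
$$(i\partial_t+\Delta)y=\Pi_M\sum_R\mathcal G_R+\omega(u)z+\dot\theta(v-\ell)+e_u-e_v.\tag{6.1}$$
We have $\dot\theta_k=\sum_{j\ne k}\hat V(k-j)a_j$, where $a_j=|\hat u_j|^2-|\hat v_j|^2$. Since $\theta_j$ is real,
$$a_j=\operatorname{Re}\big(\overline{(\hat u_j+\hat v_j)}\,\hat y_j\big)+\theta_j\operatorname{Im}\big(\overline{(\hat u_j+\hat v_j-2\hat\ell_j)}\,\hat\ell_j\big).$$
Therefore $\|a(t)\|_{\ell^2(\Lambda_K)}\lesssim K^{-1+3s}(Y+\|\theta(t)\|_{\ell^\infty})$.

We represent $\dot\theta$ on $\Lambda_K$ as a superposition of multipliers in $\mathcal M_K$. The terms with $\langle j\rangle\le K/8$ already have this form, with total weight $K^{-\beta}\sum_{\langle j\rangle\le K/8}|a_j|$.

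For $K'\ge K/4$, let $V'$ be the part of $V$ with frequencies $0<|q|\le5K'$. The terms with $j\in\Lambda_{K'}$ sum to
$$\int e^{-ik\cdot x_0}\,V'(x_0)\sum_{j\in\Lambda_{K'}}a_je^{ij\cdot x_0}\,dx_0.$$
By Cauchy–Schwarz, their total weight is $\lesssim(K')^{3/2-\beta}\|a\|_{\ell^2(\Lambda_{K'})}$.

Altogether the weight is $\lesssim K^{-\eta+3s}(Y+\|\theta(t)\|_{\ell^\infty})$. The ordinary Gronwall inequality gives $\|\theta\|_{\ell^\infty}\lesssim Y$. Integrating the representation in time and using (3.3), we obtain
$$[\theta\ell_K]\lesssim K^{-\eta/2}Y,\qquad[z_K]\lesssim K^{2s}Y,\qquad\|\Delta_K(\omega(u)z+\dot\theta(v-\ell))\|_2\lesssim K^{-\eta/2}Y.\tag{6.2}$$

**Step 3: the nonresonant terms.** Put $d_{K_1K_2}=u_{K_1}\bar u_{K_2}-v_{K_1}\bar v_{K_2}$, and define
$$D=\max_{K_1,K_2,\ q\ne0}\max(K_1,K_2)^{c_2}|q|^{-3}\|\hat d_{K_1K_2}(q)\|_{L^2(I)},\qquad Z=Y+D.$$
We claim that
$$\|\mathcal G_R\|_{\mathcal Y_{2s}}\lesssim R^{-c_1/2}Z.\tag{6.3}$$
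Write
$$\mathcal G_R=\mathcal N_R(u,u,z)+\sum_{K_1,K_2}\big(\mathcal N_R(z_{K_1},u_{K_2},v)+\mathcal N_R(v_{K_1},z_{K_2},v)\big).$$
Lemma 4.2(b) bounds the first term. For a summand, let $J=\max(R,K_1,K_2)$.

If $J\le R^{16/c_2}$, Lemma 4.2(c) bounds its $\mathcal Y_{2s}$ norm by $CR^{-\eta}J^{6s}Y$. These terms sum to $O(R^{-\eta/2}Y)$, since $s\ll\eta c_2$.

If $J>R^{16/c_2}$, the summand is $(V_R*d_{K_1K_2})v$ minus two terms of type $\mathcal D_R$. By Lemma 4.2(a) and (2.2), its norm is $\lesssim R^7J^{-c_2}D+R^3J^{-1}Y$. These terms sum to $O(R^{-1}Z)$. This proves (6.3).

**Step 4: the density.** We show that
$$D\lesssim Y+\xi^{1/8}.\tag{6.4}$$
Fix $K_1,K_2$ and $q\ne0$. From now on $J=\max(K_1,K_2)$ and $d=d_{K_1K_2}$. Lemma 4.2(a) and (A2) give
$$\|\hat d(q)\|_{L^2(I)}\lesssim|q|^2J^{3s}Y,\qquad|\hat d(q)|\lesssim J^{-1/2+\epsilon}.\tag{6.5}$$
Let $J_0=J_0(A,T)$ be large. If $J\le J_0$ or $|q|\ge J^{2c_2}$, the contribution to $D$ is $O_{J_0}(Y)$. If $J\ge\xi^{-1/2}$, it is $O(\xi^{1/8})$. In the remaining case we prove, with a constant independent of $J_0$, that
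$$\|\hat d(q)\|_{L^2(I)}\lesssim|q|^2J^{-2c_2}(Z+\xi^{1/8}).\tag{6.6}$$
Taking $J_0$ large then absorbs the term containing $D$ and gives (6.4).

In this case we may assume $K_1,K_2\in\{J/2,J\}$. We use the notation $L,\Pi,\chi,O$ of (A7), at scale $K=\min(2J,M)$. We have $|q|\le L$, and $T\le L$ for $J_0$ large.

*(i) Approximating the potential.* Put
$$W_R=V_R*|u|^2,\qquad W'_R=V_R*(|u|^2-|v|^2).$$
A subscript $\le L$ denotes the sum over $R\le L$.

With $J'=\max(K',K'')$, the nonzero Fourier modes of $u_{K'}\bar u_{K''}$ are $O((J')^{-1/2+\epsilon})$. Their time derivatives are $O((J')^4)$, since $\|\partial_tu\|_{H^{-3}}\lesssim1$. Interpolating and summing shows that the Fourier coefficients of $W_{\le L}$ are bounded in $C^{1/20}(I)$. So, for $J_0$ large, there is $\widetilde W\in\mathcal P_L$ with
$$\|W_{\le L}-\widetilde W\|_\infty\lesssim L^{-7}.$$
Let $U$ be its propagator.

By Lemma 4.2(b) and (2.2),
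$$\|\Pi W_R\Pi f\|_{\mathcal Y}\lesssim R^{-c_1/2}\|f\|_X\qquad(R\le L).\tag{6.7}$$
Thus $\Pi\widetilde W\Pi$ is bounded from $X$ to $\mathcal Y$, uniformly in $J$. Put $\mathcal L=i\partial_t+\Delta-\Pi\widetilde W\Pi$. The Gronwall principle gives, for $f=\Pi f$,
$$\|f\|_X\lesssim\|f(0)\|_2+\|\mathcal Lf\|_{\mathcal Y}.\tag{6.8}$$
We also need a commutator bound. If $F$ has frequencies $|q'|\le2L$ and $f=\Pi_Mf$, then
$$\|\Pi_M\chi(Ff)-\Pi F\chi f\|_{L^2_x}\lesssim LJ^{-1}\|\hat F\|_{\ell^1}\|\Pi f\|_{L^2_x}.\tag{6.9}$$

*(ii) Approximating $u$.* Put $\psi=U(t)\chi\phi$ and $r=\chi u-\psi$. Then $r(0)=0$. Up to a commutator of size $O(J^{-1/3})$ from (6.9), $\mathcal Lr$ equals
$$\Pi_M\chi\Big[(W_{\le L}-\widetilde W)u-\sum_{R\le L}\mathcal D_R(u,u,u)+\sum_{R>L}\mathcal N_R(u,u,u)+\omega(u)u+e_u\Big].$$
By Lemma 4.2(a), (2.2), (5.1), (3.3) and Step 1, the five terms have $\mathcal Y$ norms at most constant multiples of
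$$J^sL^{-6},\qquad J^{-1},\qquad J^sL^{-c_1/2},\qquad J^{-\eta/2},\qquad J^{2s}\xi .$$
Since $\xi\le J^{-2}$, (6.8) gives
$$\|r\|_X\lesssim J^sL^{-c_1/2}.\tag{6.10}$$

*(iii) Approximating $y$.* Let $L_1$ be the largest dyadic integer with $L_1\le L^{c_1/20}$. Then $L_1^{-c_1/2}\sim J^{-3c_2}$. By the definition of $D$, the $q'$-th Fourier coefficient of $W'_{\le L_1}$ is $O(|q'|^3D)$ in $L^2(I)$. In particular $\|W'_{\le L_1}\|_2\lesssim L_1^5Z$. Put
$$\zeta(t)=-iU(t)\int_0^tU(t')^*\Pi\big(W'_{\le L_1}\psi\big)(t')\,dt',\qquad r'=\chi y-\zeta.$$
Then $\mathcal L\zeta=\Pi(W'_{\le L_1}\psi)$. For $R\le L_1$, insert into (6.1) the identity
$$\mathcal G_R=W_Ry+W_R'u-iW_R(\theta\ell)-W'_Rz-\big(\mathcal D_R(u,u,u)-\mathcal D_R(v,v,v)\big).$$
The table lists all the resulting terms of $\mathcal Lr'$, omitting outer projections.

| Term | Bound in $\mathcal Y$ | Source |
|---|---|---|
| $\sum_{R>L_1}\mathcal G_R$ | $J^{2s}L_1^{-c_1/2}Z$ | (6.3) |
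| $(W_{\le L_1}-\widetilde W)\chi y$ | $J^{2s}L_1^{-c_1/2}Y$ | (6.7) |
| $W'_{\le L_1}r$ | $L_1^6J^sL^{-c_1/2}Z\le J^sL_1^{-4}Z$ | Lemma 4.2(a), (6.10) |
| $W_{\le L_1}(\theta\ell)$ | $L_1^3J^{-\eta/2}Y$ | Lemma 4.2(a), (6.2) |
| $W'_{\le L_1}z$ | $L_1^6J^{2s}Z^2$ | Lemma 4.2(a), (6.2) |
| differences of the $\mathcal D_R$ | $J^{-1}Y$ | (2.2) |
| commutators from $W_{\le L_1}y$ and $W'_{\le L_1}u$ | $J^{-1/3}Z$ | (6.9) |
| $\omega(u)z+\dot\theta(v-\ell)$ | $J^{-\eta/2}Y$ | (6.2) |
| $e_u-e_v$ | $J^{2s}\xi$ | Step 1 |

Also $\|r'(0)\|_2\lesssim\xi$. By (6.8),
$$\|r'\|_X\lesssim J^{2s-3c_2}Z+J^{1/20}(Z^2+\xi).\tag{6.11}$$

*(iv) The cancellation.* With inner products linear in the first variable,
$$\hat d(q)=\langle Oz,u\rangle+\langle Ou,z\rangle-\langle Oz,z\rangle.$$
On $\Lambda_{K_1}\cup\Lambda_{K_2}$ we have $u=\psi+r$ and $z=\zeta+r'-i\theta\ell$. Since $W'_{\le L_1}$ is real, the main term is
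$$\langle O\zeta,\psi\rangle+\langle O\psi,\zeta\rangle=-i\sum_{q'}\int_0^t\widehat{W'_{\le L_1}}(t',q')\,\big\langle[O(t),E_{q'}(t')]\chi\phi,\chi\phi\big\rangle\,dt'.$$
By (A7) and Cauchy–Schwarz, its $L^2(I)$ norm is $\lesssim J^{-1/3+\epsilon}L_1^6D\lesssim J^{-1/4}Z$.

We bound the other terms by Lemma 4.2(a), using (6.2), (6.10) and (6.11). The result is
$$\|\hat d(q)\|_{L^2(I)}\lesssim|q|^2\big(J^{-2c_2}Z+J^{1/10}(Z^2+\xi)\big).$$
Combine this with the second bound in (6.5), using $\min(a,b+c)\le b+\sqrt{ac}$. This replaces $J^{1/10}(Z^2+\xi)$ by $J^{-1/6}(Z+\xi^{1/2})$, which proves (6.6).

**Step 5: conclusion.** By (6.2)–(6.4), the right side of (6.1) has $\mathcal Y_{2s}$ norm $\lesssim Y+\xi^{1/8}$ on every initial subinterval. The Gronwall principle gives $Y\lesssim\xi^{1/8}=\kappa^\alpha$. Finally, $\|z_K(t)\|_{L^2}\lesssim K^{1/2+2s}Y$ by (6.2), so $\|z(t)\|_{H^{-1}}\lesssim\kappa^\alpha$. ∎

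Control passes from one solution to a nearby one. Put $\gamma=\alpha/(2C_0)$.

**Corollary 6.2.** *Given $A$ and $T$, there is $\kappa_0>0$ with the following property. Let $u,v$ solve (2.1) on $[-T,T]$ with cutoffs $N\le N'$, and let $v$ be $A$-controlled. Suppose*
$$\|u(0)-v(0)\|_{H^{-1}}+\frac1N-\frac1{N'}\le\kappa\le\kappa_0,$$
*and $\mathsf A_K(u(t))\le A$ whenever $\kappa^{-\gamma}<K\le N$ and $|t|\le T$. Then $u$ is $(A+1)$-controlled.*

*Proof.* By (3.1), $u$ is $(A+1)$-controlled at time $0$. As long as it is $(A+2)$-controlled, Theorem 6.1 and (3.1) give
$$\mathsf A_K(u(t))\le A+C\kappa^{\alpha/2}\le A+1\qquad\text{for }K\le\min(N,\kappa^{-\gamma}).$$
A continuity argument finishes the proof. ∎

## 7. Proof of Theorem 1.1

**Moment bounds.** By Jensen's inequality, $Z_N\ge1$. So by (H2), the densities $d\nu_N/d\mu$ are bounded in $L^2(\mu)$. Lemma 3.1 and stationarity give
$$\|\mathsf A_K(\Psi^N_t\phi)\|_{L^p(\nu_N)}\lesssim_pK^{-\epsilon/2}\qquad(K\le N,\ t\in\mathbb R).$$
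They also bound all moments of the $H^{-3}$ norms of $\Psi_t^N\phi$ and $\partial_t\Psi_t^N\phi$, uniformly in $N$ and $t$.

By (3.1) and the embedding $H^1_t\subset C_t^{1/2}$, we may replace $[-T,T]$ by a grid of $O_T(K^C)$ times, with an error $O_{p,T}(K^{-1})$ in $L^p$. Taking $p$ large gives
$$\Big\|\sup_{|t|\le T}\mathsf A_K(\Psi_t^N\phi)\Big\|_{L^p(\nu_N)}\lesssim_{p,T}K^{-\epsilon/4}.\tag{7.1}$$

Define
$$\mathcal A^N_T(\phi)=\max_{K\le N}\sup_{|t|\le T}\mathsf A_K(\Psi_t^N\phi).$$
Let $E_{N,T}$ be the event that $\mathsf A_K(\Psi^N_t\phi)>1$ for some $N^{\gamma/4}<K\le N$ and some $|t|\le T$. By (7.1), the integrals $\int\mathcal A_T^N\,d\nu_N$ are bounded in $N$, and $\nu_N(E_{N,T})\lesssim_{p,T}N^{-p}$ for every $p$. Lemma 3.1 then gives
$$\nu(E_{N,T})\le C\nu_N(E_{N,T})+\nu(\mathcal V_N-\mathcal V>1)\lesssim_{p,T}N^{-p}.\tag{7.2}$$

**Convergence.** Let
$$\Sigma_0=\{\phi\in H^{-1/2-}:\sup_N\mathcal A_T^N(\phi)<\infty\text{ for every }T\in\mathbb N\}.$$
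The densities of $\nu_N$ converge almost surely to a positive limit. By Fatou's lemma, for almost every $\phi$ there is $A\ge1$ such that $\mathcal A_T^{N'}(\phi)\le A$ for infinitely many $N'$.

By (7.2) and Borel–Cantelli, almost every $\phi$ lies outside $E_{N,T}$ for all large $N$. For such $\phi$, apply Corollary 6.2 with $\kappa=N^{-1/4}$; its hypothesis on the data follows from (3.3). We obtain $\mathcal A_T^N(\phi)\le A+1$ for all large $N$. Thus $\nu(\Sigma_0)=1$.

For $\phi\in\Sigma_0$, Theorem 6.1 shows that $\Psi^N_t\phi$ converges in $C([-T,T];H^{-1})$ to a limit $\Psi_t\phi$, at rate $N^{-\alpha/3}$. By Proposition 5.1, $\Psi_t^N\phi-e^{it\Delta}\Pi_N\phi$ is bounded in $C([-T,T];H^{-2s})$. Interpolation then gives convergence in $C([-T,T];H^r)$ for every $r<-1/2$.

By (3.3), $\lambda_N(\phi)$ converges to a limit $\lambda(\phi)$ at rate $N^{-1/3}$. This proves assertion 1 on $\Sigma_0$, with
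$$\Phi_t\phi=e^{-it\lambda(\phi)}\Psi_t\phi.$$

By (A4), $\|\mathcal F_N(\Phi_t^N\phi)-\mathcal F_K(\Phi_t^N\phi)\|_{H^{-1}}\lesssim K^{-\eta/2}$ for $K\le N$ and $|t|\le T$. The bound from (A4) also passes to $\Phi_t\phi$, by continuity. Letting $N\to\infty$ and then $K\to\infty$ in (1.1) proves assertion 2. In the same way, (3.3) gives $\lambda(\Psi_t\phi)=\lambda(\phi)$.

**Invariance.** For bounded continuous $F$ on $H^{-1}$, pass to the limit in
$$\int F(\Psi_t^N\phi)\,d\nu_N=\int F(\Pi_N\phi)\,d\nu_N.$$
This gives $(\Psi_t)_*\nu=\nu$. The same argument gives $(\Phi_t)_*\nu=\nu$.

**An invariant set.** Define
$$\Sigma=\Big\{\phi\in\Sigma_0:\sup_N\sup_{|t'|\le T}\mathcal A^N_T(\Psi_{t'}\phi)<\infty\text{ for every }T\in\mathbb N\Big\}.$$
By continuity the suprema may be taken over rational times, so $\Sigma$ is Borel. We show that it has full measure.

Fix $T$, and take a grid in $[-T,T]$ of spacing $N^{-3-1/\gamma}$. By invariance, (7.2) and Borel–Cantelli, for almost every $\phi\in\Sigma_0$ and all large $N$, we have $\Psi_{t'}\phi\notin E_{N,T}$ at every grid point $t'$.

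Put $A=1+\sup_{N'}\mathcal A^{N'}_{2T}(\phi)$. For a grid point $t'$, apply Corollary 6.2 to $\Psi^N_t\Psi_{t'}\phi$ and $\Psi^{N'}_{t+t'}\phi$, with $N'$ large and $\kappa=N^{-1/4}$. This gives $\mathcal A^N_T(\Psi_{t'}\phi)\le A+1$.

The map $t'\mapsto\Pi_N\Psi_{t'}\phi$ has Lipschitz constant $O(N^2)$ in $H^{-1}$. So we can apply Corollary 6.2 again, with equal cutoffs and $\kappa=N^{-1/\gamma}$, to compare any time with a nearby grid point. The condition on large $K$ is now empty. We obtain $\mathcal A^N_T(\Psi_{t'}\phi)\le A+2$ for all $|t'|\le T$. The finitely many small $N$ are handled by compactness. Thus $\nu(\Sigma)=1$.

**The group property.** Let $\phi\in\Sigma$. Then $\Psi_{t'}\phi\in\Sigma_0$ for all $t'$. The solutions $\Psi^N_t\Psi_{t'}\phi$ and $\Psi^N_{t+t'}\phi$ are controlled uniformly in $N$, and the $H^{-1}$ distance between their data tends to $0$. Theorem 6.1 gives $\Psi_t\Psi_{t'}\phi=\Psi_{t+t'}\phi$. It follows that $\Psi_{t'}\phi\in\Sigma$.

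Finally, $\Sigma$ and $\lambda$ are invariant under constant phases, $\Psi_t$ commutes with them, and $\lambda$ is conserved. So the same properties hold for $\Phi_t$. This proves assertion 3. ∎

## 8. Proof of Proposition 1.2

We follow the variational strategy of [BG, Br, OOT]. We may again assume $\beta<1$. Let $\phi$ have law $(\Pi_N)_*\mu$, and let $h$ range over $\operatorname{Ran}\Pi_N$. The dual form of the Gaussian transport inequality [BoG] states that
$$\log\mathbb Ee^{-F(\phi)}\le\mathbb E\sup_h\big(-F(\phi+h)-\|h\|_{H^1}^2\big).\tag{8.1}$$

Put $Q(h)=\int(V*|h|^2)|h|^2$ and $E=1+\|h\|_{H^1}^2+Q(h)$. We have $\|h\|_2^4\lesssim Q(h)$. If $\hat V\ge0$, this follows from the zero mode. In the other case, partition the torus into small cubes and use Cauchy–Schwarz. Consequently
$$\|h\|_{H^a}^2\lesssim E^{(1+a)/2}\qquad(0\le a\le1).$$
We also use the product estimate $\||h|^2\|_{H^{2a-3/2}}\lesssim\|h\|_{H^a}^2$ for $0<a\le1$.

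Expanding the Wick polynomial gives
$$\mathcal V_N(\phi+h)=\mathcal V_N(\phi)+2\operatorname{Re}\langle\mathcal F_N(\phi),h\rangle+\mathcal B_\phi(h)+2\operatorname{Re}\langle(V*|h|^2)h,\phi\rangle+\tfrac12Q(h),$$
where $\mathcal B_\phi$ is quadratic in $h$. We bound each of the first four terms by $\Xi E^{1-c}$. Here $c>0$, and the random variable $\Xi$ does not depend on $h$ and has all moments bounded uniformly in $N$.

For the first two terms, this follows from the bounds on $\mathcal V_N$ and $\mathcal F_N$ in Lemma 3.1, which use only the decay of $\hat V$.

For $\mathcal B_\phi$, take $a=1-\eta/4$. One of its terms is $\int(V*(|\phi|^2-\sigma_N))|h|^2$, which is bounded by
$$C\|V*(|\phi|^2-\sigma_N)\|_{H^{3/2-2a}}\|h\|_{H^a}^2.$$
The others are bilinear forms in $h,\bar h$ whose kernels are $V(x-y)$ times a Wick product of $\phi$ or $\bar\phi$ at $x$ and at $y$. We bound them by their Hilbert–Schmidt norms on $H^a$. Since $\sum_k\langle k\rangle^{-2a}n_{k+q}\lesssim\langle q\rangle^{1-2a}$, all these norms have second moment
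$$\lesssim\sum_q\langle q\rangle^{-2\beta+2-4a}=\sum_q\langle q\rangle^{-3-\eta}<\infty.$$
Hypercontractivity gives the higher moments.

For the cubic term, put $f=(V*|h|^2)h$. Since $V\ge0$, Cauchy–Schwarz gives
$$\|f\|_1\le Q(h)^{1/2}\|h\|_2\lesssim E^{3/4},$$
$$\|\nabla f\|_1\le\big(\|V*|h|^2\|_2+2Q(h)^{1/2}\big)\|\nabla h\|_2\lesssim E^{5/4-\eta/4}.$$
In the last step we used $\|V*|h|^2\|_2\lesssim\||h|^2\|_{H^{-\beta}}\lesssim\|h\|^2_{H^{(1-\eta)/2}}$. Interpolation gives $\|f\|_{B^r_{1,1}}\lesssim E^{1-c}$ for some $r$ slightly larger than $1/2$. The dual norm $\|\phi\|_{B^{-r}_{\infty,\infty}}$ has uniformly bounded moments.

Therefore
$$-2\mathcal V_N(\phi+h)-\|h\|_{H^1}^2\le1-E+C\Xi E^{1-c}\le C'(1+\Xi^{1/c}).$$
Inequality (8.1) now gives (H2). ∎
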